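\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title[Ranking with ties]{Ranking with Ties: An Approximation Scheme for Feedback Arc Set under the Triangle Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a polynomial-time approximation scheme for minimum feedback arc set with weights that satisfy the triangle inequality. It applies to the aggregation of rankings with ties and to one-sided crossing minimization.
\end{abstract}

\maketitle

\section{Introduction}

Imagine that a jury has graded $n$ candidates and must now publish a single list. A juror objects to each pair of candidates listed against her preference, and does not care about pairs to which she gave equal grades. How close to the smallest number of objections can one get in polynomial time? Without ties, this is Kemeny rank aggregation, for which Kenyon-Mathieu and Schudy \cite{KS} found an approximation scheme. With ties, Ailon \cite{Ailon} obtained the ratio $3/2$ in 2007. To our knowledge this ratio has not been improved, and the existence of an approximation scheme has remained open.

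We work with the usual abstract form of the problem. We are given a set $V$ of $n$ elements and nonnegative rational weights $c(u,v)$, the price of listing $u$ before $v$. Throughout, $c(u,u)=0$ and
\begin{equation}\label{tri}
c(u,v)\le c(u,z)+c(z,v)\qquad\text{for all }u,v,z\in V.
\end{equation}
An \emph{order} is a bijection $\sigma:V\to\{1,\dots,n\}$, its cost is
\[
C(\sigma)=\sum_{\sigma(u)<\sigma(v)}c(u,v),
\]
and $\opt$ is the least cost of an order. We show that, for every fixed $\alpha>0$, an order with
\[
C(\sigma)\le(1+\alpha)\,\opt
\]
can be found in polynomial time.

One step of our proof parallels the analysis of Quicksort with unreliable comparisons by Alonso, Chassaing, Gillet, Janson, Reingold and Schott \cite{ACGJRS}. They price a faulty partition step by means of a correction that exists only in the analysis. The price is the sum of the distances travelled by the misplaced elements, plus terms that are quadratic in their number and negligible when errors are sparse. We regard an optimal order as the truth, and each cut of a locally optimal order as a faulty partition step. We prove that the misplaced elements which travel far are always sparse, so that a decomposition of the same kind applies to them. The other misplaced elements are avoided by choosing the cuts at random.

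The results are stated in Section \ref{S:results}. Section \ref{S:errors} studies the errors of a cut, and Section \ref{S:tools} recalls three algorithmic tools. The main work is done in Section \ref{S:structure}, which describes locally optimal orders. In Section \ref{S:proofs} we deduce approximation schemes for:
\begin{itemize}
\item all weights that satisfy \eqref{tri},
\item rankings with ties,
\item crossings in two-layer drawings.
\end{itemize}

\section{Results}\label{S:results}

Set
\[
d(u,v)=c(u,v)+c(v,u),\qquad b(u,v)=c(u,v)-c(v,u).
\]
By \eqref{tri}, $d$ is a pseudometric. For $W\subseteq V$, let $D(W)$ be the sum of $d(u,v)$ over the unordered pairs in $W$.

\subsection{General weights}

\begin{thm}\label{T:main}
There is a deterministic algorithm which, given $\alpha\in(0,1]$ and weights satisfying \eqref{tri}, returns an order of cost at most $(1+\alpha)\,\opt$. Its running time is $2^{2^{O(\alpha^{-5})}}$ times a fixed polynomial in the size of the input.
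\end{thm}

Under \eqref{tri}, Quicksort has ratio $2$ \cite{ACN}, and Quicksort guided by a linear program has ratio $3/2$ \cite{Ailon}; see \cite{vZW} for deterministic versions. The scheme of \cite{KS} does not need \eqref{tri}, but it needs all the numbers $d(u,v)$, $u\ne v$, to lie within a constant factor of each other. Here they may vanish or range over many scales. One can equalize them by adding the same amount to $c(u,v)$ and $c(v,u)$, but the constant so added to the cost may be far larger than $\opt$.

\subsection{Rankings with ties}

A \emph{ranking with ties} is given by grades $g:V\to\mathbb Q$. An order $\sigma$ \emph{contradicts} it on the pair $(u,v)$ if $\sigma(u)<\sigma(v)$ and $g(u)<g(v)$.

\begin{thm}\label{T:ties}
Given any list of rankings with ties, one can find, within the time bound of Theorem \ref{T:main}, an order whose total number of contradictions is at most $1+\alpha$ times the minimum.
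\end{thm}

This is the partial rank aggregation problem of \cite{Ailon}. Schemes were known for rankings without ties \cite{KS} and for top-lists, in which ties occur only in the last position \cite{MM}.

\subsection{Crossings in two-layer drawings}

A bipartite graph is drawn with straight edges and with its two vertex classes on two parallel lines. In \emph{one-sided crossing minimization}, the order of one class is given, and the other class is to be ordered so that as few pairs of edges as possible cross.

\begin{thm}\label{T:cross}
One-sided crossing minimization can be approximated within a factor $1+\alpha$, within the time bound of Theorem \ref{T:main}.
\end{thm}

This problem is a basic step in layered graph drawing \cite{STT}. Eades and Wormald \cite{EW} proved it NP-hard and gave the ratio $3$. The best ratio we know of for general graphs is Nagamochi's $1.4664$ \cite{Nag}.

\subsection{Locally optimal orders}

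The three theorems rest on the following one. A \emph{move} takes one element out of an order and reinserts it elsewhere. An order $\pi$ is \emph{$\eps$-stable} if no move lowers its cost by more than $\eps C(\pi)/n$. A \emph{block} of $\pi$ is a set of elements that are consecutive in $\pi$.

\begin{thm}\label{T:structure}
Let $0<\eps\le1/250$, let $\pi$ be $\eps$-stable, and set $\Gamma=C(\pi)+\opt$. There is a partition $\mathcal W$ of $V$ into blocks of $\pi$ such that
\begin{enumerate}
\item[(i)] some order obtained from $\pi$ by rearranging each block internally has cost at most $\opt+224\,\eps\Gamma$;
\item[(ii)] $\sum_{W\in\mathcal W}D(W)\le \exp(10\eps^{-5})\,\Gamma$.
\end{enumerate}
\end{thm}

By (i), little is lost if the blocks are sorted separately. By (ii), it is enough to sort each block $W$ with an error that is a small multiple of $D(W)$, which known methods can do. The partition depends on an optimal order, but dynamic programming can search over all partitions into blocks.

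\begin{remark}
The plan of the algorithm (single moves, division into blocks, an additive approximation in each block) is that of \cite{KS}. There the cuts are made near the middle of the current sublist. With ties, such a cut may split a large group of nearly indistinguishable elements that carries most of the optimal cost. What is new here is the choice of the cuts and the proof that they are cheap.
\end{remark}

\begin{remark}
All three problems are NP-hard with polynomially bounded integer costs \cite{BTT,EW}. Hence none of them has a scheme that is also polynomial in $1/\alpha$, unless $\mathrm P=\mathrm{NP}$.
\end{remark}

\section{The errors of a partition step}\label{S:errors}

In this section and in Section \ref{S:structure}, we fix $\eps$, $\pi$ and $\Gamma$ as in Theorem \ref{T:structure}, and an optimal order $\pi^*$. We write
\[
x_u=\pi(u),\qquad y_u=\pi^*(u).
\]
A \emph{gap} is one of the numbers $\frac12,\frac32,\dots,n+\frac12$. Let $I_u$ be the set of gaps between $x_u$ and $y_u$, and $L_u=|I_u|=|x_u-y_u|$.

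Cutting $\pi$ at the gap $k$ sends the elements with $x_u<k$ to the left and the others to the right. With respect to $\pi^*$, the element $u$ is misplaced by this step exactly when $k\in I_u$. The number of errors is thus
\[
s(k)=\#\{u: k\in I_u\}.
\]
When we pass from $k$ to $k+1$, only an element with $x_u=k+\frac12$ or $y_u=k+\frac12$ can enter or leave the set of misplaced elements. So this set changes by at most two elements, and in particular
\begin{equation}\label{lip}
|s(k+1)-s(k)|\le2.
\end{equation}

\subsection{The weight of the errors}

For an order $\sigma$, let $\Delta(\pi,\sigma)$ be the sum of $d(u,v)$ over the \emph{inversions}, that is, the unordered pairs that $\pi$ and $\sigma$ list differently. For such a pair one order pays $c(u,v)$ and the other pays $c(v,u)$, so
\begin{equation}\label{kendall}
\Delta(\pi,\sigma)\le C(\pi)+C(\sigma).
\end{equation}
Set
\[
\varphi(k)=\sup_f\Bigl|\sum_{x_v<k}f(v)-\sum_{y_v<k}f(v)\Bigr|,
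\]
where $f$ ranges over the functions on $V$ that are $1$-Lipschitz for $d$. Let $\bar I_u$ be the closed interval with ends $x_u$ and $y_u$, and set
\[
M_u=\sum_{z:\,x_z\in\bar I_u}d(u,z),\qquad M^*_u=\sum_{z:\,y_z\in\bar I_u}d(u,z).
\]
The last two bounds below are weighted forms of the Diaconis--Graham inequality \cite{DG}; related forms appear in \cite{KV}.

\begin{lem}\label{L:transport}
We have $\sum_k\varphi(k)\le\Gamma$, $\sum_uM_u\le4\Gamma$ and $\sum_uM^*_u\le4\Gamma$.
\end{lem}

\begin{proof}
Transform $\pi$ into $\pi^*$ by adjacent transpositions, one for each inversion. Exchanging $u$ and $v$ across the gap $k$ changes the sum of $f$ to the left of $k$ by at most $d(u,v)$, and does not change the sum to the left of any other gap. So $\varphi(k)$ is at most the total $d$-weight of the exchanges made at $k$, and $\sum_k\varphi(k)\le\Delta(\pi,\pi^*)\le\Gamma$.

If $x_u<y_u$, the choice $f=d(u,\cdot)$ gives
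\begin{align*}
M_u&\le\varphi(y_u+\tfrac12)+\sum_{y_z\le y_u}d(u,z)-\sum_{x_z<x_u}d(u,z)\\
&\le\varphi(y_u+\tfrac12)+\sum_{y_z<y_u,\ x_z>x_u}d(u,z).
\end{align*}
The last sum runs over inversions that contain $u$. If $x_u>y_u$, we use the sums to the right of $y_u-\frac12$ in the same way, and if $x_u=y_u$, then $M_u=0$. When we sum over $u$, each gap and each inversion occurs at most twice. The bound for $M^*_u$ follows by exchanging the roles of $\pi$ and $\pi^*$.
\end{proof}

\subsection{Errors that travel far are sparse}

A nonempty interval $J$ of gaps is called \emph{narrow} if
\[
\min_{k\in J}s(k)\le\eps^4|J|.
\]

\begin{lem}\label{L:sparse}
Let $\Lambda\subseteq V$, and for each $u\in\Lambda$ let $J_u\subseteq I_u$ be a narrow interval. Then, for every gap $k$,
\[
\sum_{u\in\Lambda:\ k\in J_u}\frac1{|J_u|}\le5\eps^2 .
\]
\end{lem}

\begin{proof}
We may assume that the sum is not empty. Let $t>0$. If $k\in J_u$ and $|J_u|\le t$, then $J_u$ contains a gap at which $s\le\eps^4t$. It therefore contains the nearest such gap in $(-\infty,k]$ or the nearest one in $[k,\infty)$. Each of these two gaps lies in at most $\eps^4t$ of the sets $I_u$. So at most $2\eps^4t$ terms of the sum have $|J_u|\le t$.

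Let $t_0$ be the least length $|J_u|$ occurring in the sum. By \eqref{lip}, the number of terms is at most $s(k)\le\eps^4t_0+2t_0\le3t_0$. The terms with $|J_u|\le t_0/\eps^2$ contribute at most $2\eps^2t_0/t_0$, and the others at most $3t_0\cdot\eps^2/t_0$.
\end{proof}

\subsection{A length on the gaps}

Set $T=2\eps^{-5}$. Give the gap $k$ the length $1/s(k)$ if $s(k)>0$, and the length $T$ if $s(k)=0$. Let $\tau(J)$ be the total length of a set $J$ of gaps. By the definition of narrowness,
\begin{equation}\label{notnarrow}
\tau(J)\le\eps^{-4}\qquad\text{if the interval $J$ is not narrow.}
\end{equation}
The \emph{inner gaps} of a block of $\pi$ are those between its first and last elements.

\begin{lem}\label{L:mass}
Let $\mathcal W$ be a partition into blocks of $\pi$ such that the inner gaps of each block have total length less than $T$. Then
\[
\sum_{W\in\mathcal W}D(W)\le e^{5T}\Gamma.
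\]
\end{lem}

\begin{proof}
Set $m(z)=\sum_{u:\,x_z\in\bar I_u}d(u,z)$ and $m(W)=\sum_{z\in W}m(z)$. By Lemma \ref{L:transport}, $m(V)=\sum_uM_u\le4\Gamma$.

Let $W\in\mathcal W$ have $w\ge2$ elements, and let $s_0$ and $s_1$ be the least and greatest values of $s$ on its inner gaps. Then $s_0\ge1$. By \eqref{lip}, $s(k\pm1)\le s(k)e^{2/s(k)}$ for each inner gap $k$, so $s_1\le e^{2T}s_0$. Also $w-1\le Ts_1$. Hence
\[
w\le Hs_0,\qquad\text{where }H=2Te^{2T}.
\]

Let $h=\lceil s_0/4\rceil$, and let $z,z'\in W$ satisfy $0<x_{z'}-x_z\le h$. At least $s_0-2(h-1)\ge s_0/2$ elements $u$ are misplaced at every gap between $x_z$ and $x_{z'}$. For each of them, $\bar I_u$ contains $x_z$ and $x_{z'}$. Averaging $d(z,z')\le d(u,z)+d(u,z')$ over these $u$ gives
\[
d(z,z')\le\frac2{s_0}\bigl(m(z)+m(z')\bigr).
\]
For arbitrary $z,z'\in W$ with $x_z<x_{z'}$, go from $z$ to $z'$ by steps of $h$ positions, the last step being possibly shorter. This yields
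\[
d(z,z')\le\frac4{s_0}\Bigl(m(z')+\sum_{v\in W:\ x_v\equiv x_z\ (\mathrm{mod}\ h)}m(v)\Bigr).
\]
A residue class contains at most $w/h+1\le4H+1$ elements of $W$. Summing over $z$ and $z'$, we get
\[
D(W)\le\frac{4w}{s_0}(4H+2)\,m(W)\le24H^2m(W).
\]
The sum over all blocks is at most $96H^2\Gamma=384T^2e^{4T}\Gamma\le e^{5T}\Gamma$.
\end{proof}

\section{Three algorithmic tools}\label{S:tools}

The tools of this section are known, and we include short proofs of the forms that we need. The first is the Quicksort bound of \cite{ACN}, with the pivot rule of \cite{vZW}.

\begin{lem}\label{L:quick}
An order of cost at most $2\,\opt$ can be found in polynomial time.
\end{lem}

\begin{proof}
Orient each pair $e=\{u,v\}$ as $u\to v$ in such a way that $c(u,v)\le c(v,u)$, and let $c^-(e)\le c^+(e)$ be its two weights. Run Quicksort, placing $v$ to the left of the pivot $z$ when $v\to z$. A pair separated at this step is listed against its orientation exactly when it forms a directed triangle with $z$. Let $B_z$ be the set of these pairs.

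In a directed triangle $u\to v\to z\to u$ we have $c(v,u)\le c(v,z)+c(z,u)$. So the weight $c^+$ of each side is at most the sum of the weights $c^-$ of the other two. Summing over the directed triangles of the current sublist gives
\[
\sum_z\sum_{e\in B_z}\bigl(c^+(e)-2c^-(e)\bigr)\le0.
\]
At each step, choose a pivot whose inner sum is nonpositive. The output then costs at most $2\sum_ec^-(e)\le2\,\opt$.
\end{proof}

The second tool was used for metric maximum cut in \cite{FK01}. Let $a(u,v)$ be any nonnegative weights, and let the $\omega_u$ be positive integers. The \emph{copied instance} has $\omega_u$ copies of each element $u$. The weight from a copy of $u$ to a copy of $v\neq u$ is $a(u,v)/(\omega_u\omega_v)$, and the weight between two copies of the same element is $0$.

\begin{lem}\label{L:copy}
The two instances have the same optimum. From an order of the copies one can compute an order of the original elements of no greater cost, in time polynomial in the size of the copied instance.
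\end{lem}

\begin{proof}
Listing the copies of each element together preserves the cost of an order. Conversely, given an order of the copies, keep one copy of each element, chosen uniformly and independently. The expected cost of the resulting order is the cost of the given one. Fix the choices one at a time, without increasing the conditional expectation.
\end{proof}

The third tool is the additive approximation of \cite{AFK,FK99}. We follow the method of Frieze and Kannan \cite{FK99}. For a matrix $R$, write $R(S,S')$ for the sum of its entries in $S\times S'$, and $\|R\|_\square=\max_{S,S'}|R(S,S')|$. We use the following theorem of Alon and Naor \cite{AN}: there are an absolute constant $\rho\in(0,1]$ and a deterministic polynomial-time algorithm that, given a rational matrix $R$, finds $S,S'$ with $|R(S,S')|\ge\rho\|R\|_\square$.

\begin{lem}\label{L:additive}
Given $W\subseteq V$ and $\eta\in(0,1)$, one can find an order of $W$ whose cost exceeds the optimum for $W$ by at most $\eta D(W)$. The time needed is $2^{(2/\eta)^{O(1)}}$ times a fixed polynomial in the size of the input.
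\end{lem}

\begin{proof}
We first treat arbitrary weights $A(u,v)\in[0,1]$ on $N$ elements, with zero diagonal, and achieve the error $5N^2/t$ for a given integer $t\ge2$.

A fractional assignment is a matrix $X\in[0,1]^{N\times t}$ with row sums $1$. Its value is
\[
\Phi(X)=\sum_{u,v}A(u,v)\sum_{i\le j}X_{u,i}X_{v,j}.
\]
The function $\Phi$ is affine in each row of $X$, so we can make the rows integral, one by one, without increasing it. Listing the resulting $t$ classes in turn gives an order of cost at most $\Phi(X)$. Conversely, cutting an optimal order into $t$ nearly equal classes gives an assignment whose value exceeds the optimal cost by at most $N^2/t$. It remains to minimize $\Phi$ within $4N^2/t$.

Set $\kappa=\rho/t^2$ and start from $R=A$. As long as the algorithm of \cite{AN} returns sets with $|R(S,S')|\ge\kappa N^2$, subtract $\pm\kappa\one_{S\times S'}$ from $R$, with the sign of $R(S,S')$. Each step lowers the sum of the squared entries by at least $\kappa^2N^2$. After $r\le\kappa^{-2}$ steps we have
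\[
A=\sum_{l=1}^r\pm\kappa\one_{S_l\times S'_l}+R,\qquad \|R\|_\square\le N^2/t^2 .
\]
The contribution of $R$ to $\Phi(X)$ is a sum of $t$ bilinear forms, one for each $i$, in vectors of $[0,1]^N$. So it is at most $N^2/t$ in absolute value. The rest of $\Phi(X)$ depends only on the $2rt$ numbers $\sum_{u\in S_l}X_{u,i}$ and $\sum_{u\in S'_l}X_{u,i}$, which lie in $[0,N]$. If each of them changes by at most $\kappa N/t^3$, this rest changes by at most $2N^2/t$. Divide $[0,N]^{2rt}$ into cubes of side $\kappa N/t^3$. For each cube, find by linear programming an assignment whose $2rt$ numbers lie in it, if there is one. The best assignment found is within $4N^2/t$ of the minimum, and there are $2^{t^{O(1)}}$ cubes.

Now let $w=|W|$ and $D=D(W)$; we may assume $D>0$. Set $D_u=\sum_{v\in W}d(u,v)$ and $\omega_u=1+\lfloor wD_u/(2D)\rfloor$. The copied instance has $N\le2w$ elements. Its weights are at most $4D/w^2$, because
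\[
c(u,v)\le d(u,v)\le\frac{D_u+D_v}{w}\le\frac{2D(\omega_u+\omega_v)}{w^2}\le\frac{4D}{w^2}\,\omega_u\omega_v .
\]
The first part and Lemma \ref{L:copy} give an error of at most $80D/t$. Take $t=\lceil80/\eta\rceil$.
\end{proof}

\section{Proof of Theorem \ref{T:structure}}\label{S:structure}

There are four steps:
\begin{enumerate}
\item We modify $\pi^*$ at random, bringing each element that travels far back to the vicinity of its position in $\pi$.
\item We write the price of this modification as a sum over single elements and over pairs.
\item We bound the expectation of each term by a multiple of $\eps\Gamma$.
\item We cut $\pi$ at random, and show that the cuts separate little of the weight of the remaining inversions.
\end{enumerate}

\subsection{A fictitious correction}

Call $u$ \emph{long} if $I_u$ is narrow, and let $\Lambda$ be the set of long elements. Let $\Lambda^+$ be the set of long elements with $x_u<y_u$, and $\Lambda^-=\Lambda\setminus\Lambda^+$. Reversing both orders and transposing $c$ preserves \eqref{tri}, the costs and stability, and exchanges $\Lambda^+$ with $\Lambda^-$. We refer to this as \emph{mirror symmetry}.

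For $u\in\Lambda$, read $I_u$ in the direction from $x_u$ to $y_u$, and let
\begin{itemize}
\item $J_u$ be the shortest narrow initial segment of $I_u$, and $R_u=|J_u|$;
\item $P_u$ be the set of the first $\lceil\eps R_u\rceil$ gaps of $I_u$;
\item $Q_u$ be the set of the last $\lceil\eps L_u\rceil$ gaps of $I_u$.
\end{itemize}
Since $s\ge1$ on $I_u$, we have $R_u\ge\eps^{-4}$. So $P_u$ is shorter than $J_u$, and is not narrow.

Choose $p_u\in P_u$ and $q_u\in Q_u$ uniformly and independently. Lemma \ref{L:sparse} applies both to $(J_u)_{u\in\Lambda}$ and to $(I_u)_{u\in\Lambda}$. It shows that, for every gap $k$,
\begin{equation}\label{spread}
\sum_{u\in\Lambda}\mathbb P(p_u=k)\le5\eps,\qquad
\sum_{u\in\Lambda}\mathbb P(q_u=k)\le5\eps .
\end{equation}
Give each element the label
\[
\lambda_u=\begin{cases}y_u&\text{if }u\notin\Lambda,\\ p_u+y_u/(4n)&\text{if }u\in\Lambda,\end{cases}
\]
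where the term $y_u/(4n)$ only serves to make the labels distinct. Let $\sigma$ list the elements by increasing label. The gaps $q_u$ do not affect $\sigma$; they are used to estimate its cost.

\begin{prop}\label{P:correct}
$\E\,C(\sigma)\le\opt+222\,\eps\Gamma$.
\end{prop}

The proof occupies the next two subsections.

\subsection{An identity for the price of the correction}

For real $t$, set
\[
F(u,t)=\sum_{x_v<t}b(v,u),\qquad F^*(u,t)=\sum_{y_v<t}b(v,u).
\]
Moving $u$ to the gap $k$ changes the cost of $\pi$ by $F(u,k)-F(u,x_u)$. By stability,
\begin{equation}\label{stable}
F(u,k)\ge F(u,x_u)-\eps\Gamma/n .
\end{equation}
By \eqref{tri}, $b(v,u)-b(v',u)\le2c(v,v')\le 2d(v,v')$. Thus $b(\cdot,u)$ is $2$-Lipschitz, and for every gap $k$,
\begin{equation}\label{compare}
|F(u,k)-F^*(u,k)|\le2\varphi(k).
\end{equation}
It is important that this bound does not depend on $u$.

In any order, the pair $\{u,v\}$ costs $c(v,u)+b(u,v)\one_{u\text{ before }v}$. Summing over pairs, we obtain
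\begin{equation}\label{identity}
C(\sigma)-\opt=\sum_{u\in\Lambda}\bigl(F^*(u,p_u)-F^*(u,y_u)\bigr)+\sum_{\{u,v\}\subseteq\Lambda}e(u,v),
\end{equation}
where the second sum is over unordered pairs of distinct elements, and
\[
e(u,v)=b(u,v)\bigl(\one_{\lambda_u<\lambda_v}-\one_{\lambda_u<y_v}-\one_{y_u<\lambda_v}+\one_{y_u<y_v}\bigr)=e(v,u).
\]
The first sum prices each long element as if it moved alone, and the second corrects for their interactions.

\smallskip
\emph{Single elements.} Let $u\in\Lambda^+$. We have
\[
F^*(u,q_u)-F^*(u,y_u)=\sum_{q_u<y_v<y_u}b(u,v),
\]
and we call this sum the \emph{tail} of $u$. Apply \eqref{compare} at $p_u$ and at $q_u$, then \eqref{stable} at $q_u$, and finally $b(v,u)\le c(v,u)$. This gives
\begin{equation}\label{single}
\begin{split}
F^*(u,p_u)-F^*(u,y_u)\le{}&\frac{\eps\Gamma}n+2\varphi(p_u)+2\varphi(q_u)\\
&+\sum_{x_u<x_v<p_u}c(v,u)+\sum_{q_u<y_v<y_u}b(u,v).
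\end{split}
\end{equation}
For $u\in\Lambda^-$ the mirror inequality holds, with the tail $\sum_{y_u<y_v<q_u}b(v,u)$.

\smallskip
\emph{Pairs.} Consider the segment with ends $\lambda_u,y_u$ and the segment with ends $\lambda_v,y_v$. The four ends are distinct. If the segments are disjoint or nested, then $e(u,v)=0$. Otherwise, name the elements so that the segment of $u$ begins first. There are four cases.
\begin{enumerate}
\item[(a)] $\lambda_u<\lambda_v<y_u<y_v$. Then $e(u,v)=b(u,v)\le c(u,v)$. Moreover $u\in\Lambda^+$, $p_v\in I_u$ and $y_v>y_u$.
\item[(b)] $y_u<y_v<\lambda_u<\lambda_v$. This is the mirror image of (a).
\item[(c)] $y_u<\lambda_v<\lambda_u<y_v$. Then $e(u,v)=b(v,u)\le c(v,u)$. Moreover $u\in\Lambda^-$ and $v\in\Lambda^+$, so $x_v<p_v\le p_u<x_u$.
\item[(d)] $\lambda_u<y_v<y_u<\lambda_v$. Then $e(u,v)=-b(u,v)$, with $u\in\Lambda^+$ and $v\in\Lambda^-$. If $q_u<y_v$ or $q_v>y_u$, the tail of $u$ or of $v$ contains the term $b(u,v)$, and we cancel $e(u,v)$ against it. Otherwise both $q_u$ and $q_v$ lie in $(y_v,y_u)$, and we use $e(u,v)\le c(v,u)$.
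\end{enumerate}
A tail term is cancelled at most once, since it determines the pair. In the remaining tail terms we bound $b$ by $c$.

For $u\in\Lambda^+$, set
\[
N_u=\{v:q_u<y_v<y_u\}\cup\{v\in\Lambda:p_v\in I_u,\ y_v>y_u\}.
\]
The union is disjoint. From \eqref{identity}, \eqref{single} and the four cases, we get
\begin{equation}\label{total}
\begin{split}
C(\sigma)-\opt\le{}&\eps\Gamma+2\sum_{u\in\Lambda}\bigl(\varphi(p_u)+\varphi(q_u)\bigr)\\
&+S_1+S_1'+S_2+S_2'+S_3+S_4,
\end{split}
\end{equation}
in which
\begin{align*}
S_1&=\sum_{u\in\Lambda^+}\ \sum_{x_u<x_v<p_u}c(v,u),&
S_2&=\sum_{u\in\Lambda^+}\ \sum_{v\in N_u}c(u,v),\\
S_3&=\sum_{\substack{u,v\in\Lambda,\ x_v<x_u\\ p_u,p_v\in(x_v,x_u)}}c(v,u),&
S_4&=\sum_{\substack{u,v\in\Lambda,\ y_v<y_u\\ q_u,q_v\in(y_v,y_u)}}c(v,u),
\end{align*}
and $S_1'$, $S_2'$ are the mirror images of $S_1$, $S_2$.

\subsection{Bounds on the terms}

In each of the next three lemmas we apply \eqref{tri} through many intermediate elements $z$, and average over $z$.

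\begin{lem}\label{L:S1}
$S_1\le9\eps\Gamma$.
\end{lem}

\begin{proof}
For $u\in\Lambda^+$, let $Z_u=\{z:x_u+R_u/2<x_z\le x_u+R_u\}$, a set of at least $R_u/2$ elements. At most $\eps R_u$ elements $v$ satisfy $x_u<x_v<p_u$, and they all precede $Z_u$ in $\pi$. Averaging $c(v,u)\le c(v,z)+d(u,z)$ over $z\in Z_u$ gives
\[
\sum_{x_u<x_v<p_u}c(v,u)\le2\eps M_u+\frac2{R_u}\sum_{z\in Z_u}\ \sum_{x_v<x_z}c(v,z).
\]
If $z\in Z_u$, then $x_z-\frac12\in J_u$. By Lemma \ref{L:sparse}, after summation over $u$ each term $c(v,z)$ of $C(\pi)$ has a coefficient of at most $10\eps^2$. With Lemma \ref{L:transport} we obtain $S_1\le8\eps\Gamma+10\eps^2\Gamma$.
\end{proof}

\begin{lem}\label{L:S2}
$\E S_2\le49\eps\Gamma$.
\end{lem}

\begin{proof}
For $u\in\Lambda^+$, let $Z^*_u=\{z:x_u\le y_z<x_u+L_u/2\}$, a set of at least $L_u/2$ elements. Every $v\in N_u$ has $y_v\ge y_u-\eps L_u$, so it follows $Z^*_u$ in $\pi^*$. Averaging $c(u,v)\le d(u,z)+c(z,v)$ over $z\in Z_u^*$ gives
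\[
\sum_{v\in N_u}c(u,v)\le\frac{2|N_u|}{L_u}M^*_u+\frac2{L_u}\sum_{z\in Z^*_u}\ \sum_{y_v>y_z}c(z,v).
\]
By \eqref{spread}, $\E|N_u|\le\eps L_u+5\eps L_u$. If $z\in Z^*_u$, then $y_z+\frac12\in I_u$. By Lemma \ref{L:sparse}, after summation over $u$ each term $c(z,v)$ of $C(\pi^*)$ has a coefficient of at most $10\eps^2$. With Lemma \ref{L:transport} we obtain $\E S_2\le48\eps\Gamma+10\eps^2\Gamma$.
\end{proof}

\begin{lem}\label{L:S3}
$\E S_3\le85\eps\,C(\pi)$ and $\E S_4\le85\eps\,C(\pi^*)$.
\end{lem}

\begin{proof}
Consider a term $c(v,u)$ of $S_3$, and let $\delta=x_u-x_v$. By \eqref{spread}, a given pair with $\delta=1$ occurs with probability at most $5\eps$. These pairs contribute at most $5\eps C(\pi)$ to $\E S_3$.

If $\delta\ge2$, at least $\delta/4$ elements $z$ satisfy $x_v+\delta/3\le x_z\le x_u-\delta/3$. Average $c(v,u)\le c(v,z)+c(z,u)$ over them. Both terms on the right occur in $C(\pi)$.

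Fix $v$ and $z$ with $h=x_z-x_v>0$. If $c(v,z)$ occurs as the first term for some $u$, then $3h/2\le\delta\le3h$. So its coefficient is at most $4/\delta\le8/(3h)$, and $p_u$ is one of the at most $3h$ gaps in $(x_v,x_v+3h)$. By \eqref{spread}, the expected number of such $u$ is at most $15\eps h$. The expected total coefficient of $c(v,z)$ as a first term is therefore at most $40\eps$. The second terms are treated in the same way, using $p_v$. Hence $\E S_3\le(5+40+40)\eps C(\pi)$.

For $S_4$, replace $\pi$, $x$ and $p$ by $\pi^*$, $y$ and $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:correct}]
By \eqref{spread} and Lemma \ref{L:transport},
\[
2\,\E\sum_{u\in\Lambda}\bigl(\varphi(p_u)+\varphi(q_u)\bigr)\le20\eps\sum_k\varphi(k)\le20\eps\Gamma .
\]
By mirror symmetry, Lemmas \ref{L:S1} and \ref{L:S2} also hold for $S_1'$ and $S_2'$. With Lemma \ref{L:S3}, the right side of \eqref{total} has expectation at most
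\[
(1+20+2\cdot9+2\cdot49+85)\,\eps\Gamma=222\,\eps\Gamma.\qedhere
\]
\end{proof}

\subsection{The choice of the cuts}

Fix an outcome for which $C(\sigma)\le\opt+222\eps\Gamma$. By \eqref{kendall} and $\eps\le1/250$, we have $\Delta(\pi,\sigma)\le2\Gamma$.

For every $u$, the gaps between $x_u$ and $\lambda_u$ have total length at most $\eps^{-4}$. Indeed, they form $I_u$ if $u\notin\Lambda$ and they lie in $P_u$ if $u\in\Lambda$, so \eqref{notnarrow} applies in both cases. Now let $\{u,v\}$ be an inversion between $\pi$ and $\sigma$, with $x_u<x_v$ and $\lambda_v<\lambda_u$. Every gap in $(x_u,x_v)$ lies in $(x_u,\lambda_u)$ or in $(\lambda_v,x_v)$. So the gaps in $(x_u,x_v)$ have total length at most $2\eps^{-4}=\eps T$.

Place each element $u$ on the real line at the point $\tau(\{k:k<x_u\})$. Let $U$ be uniform on $[0,T)$, and group together the elements that lie in the same interval $[U+jT,U+(j+1)T)$, $j\in\mathbb Z$. This defines a partition $\mathcal W$ into blocks of $\pi$. For every value of $U$, Lemma \ref{L:mass} gives assertion (ii).

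Let $\sigma'$ list the blocks as $\pi$ does, and the elements inside each block as $\sigma$ does. It differs from $\sigma$ only on those inversions between $\pi$ and $\sigma$ whose elements lie in different blocks. Each inversion is separated in this way with probability at most $\eps$, and its cost then grows by at most $d(u,v)$. Thus
\[
\E\,C(\sigma')\le C(\sigma)+\eps\Delta(\pi,\sigma)\le\opt+224\,\eps\Gamma .
\]
Some value of $U$ therefore gives assertion (i), and Theorem \ref{T:structure} is proved. \qed

\section{Proofs of Theorems \ref{T:main}, \ref{T:ties} and \ref{T:cross}}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:main}}

Set $\eps=1/\lceil675/\alpha\rceil$ and $\eta=\eps\cdot3^{-10\eps^{-5}}$. The algorithm is as follows.
\begin{enumerate}
\item Compute an order of cost at most $2\,\opt$ by Lemma \ref{L:quick}.
\item While some move lowers the cost by more than $\eps/n$ times its current value, make that move. Call the final order $\pi$.
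\item For each of the $n(n+1)/2$ blocks $W$ of $\pi$, compute an order of $W$ by Lemma \ref{L:additive} with accuracy $\eta$. Let $G(W)$ be its cost minus the cost of the restriction of $\pi$ to $W$.
\item Find a partition into blocks that minimizes $\sum_WG(W)$. Rearrange each of its blocks as computed in step (3), and output the result.
\end{enumerate}

In step (2) the cost stays between $\opt$ and $2\,\opt$, so there are at most $n/\eps$ moves. Step (4) is a shortest path computation in the acyclic graph whose vertices are the gaps and whose arcs are the blocks. Step (3) accounts for the factor $2^{(2/\eta)^{O(1)}}=2^{2^{O(\alpha^{-5})}}$ in the running time.

The order $\pi$ is $\eps$-stable, and $\Gamma\le3\,\opt$. Rearranging a block only affects the pairs inside it, so the cost of the output is $C(\pi)+\sum_WG(W)$. Compare the chosen partition with the partition $\mathcal W$ of Theorem \ref{T:structure}. The output costs at most
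\[
\opt+224\eps\Gamma+\eta\sum_{W\in\mathcal W}D(W)\le\opt+225\eps\Gamma\le(1+\alpha)\,\opt .
\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{T:ties}}

Let $c(u,v)$ be the number of rankings $g$ in the list with $g(u)<g(v)$. Then $C(\sigma)$ is the total number of contradictions. If $g(u)<g(v)$, then for every $z$ we have $g(u)<g(z)$ or $g(z)<g(v)$. So \eqref{tri} holds, as observed in \cite{Ailon}, and Theorem \ref{T:main} applies. \qed

\subsection{Proof of Theorem \ref{T:cross}}

Let $V$ be the class to be ordered, with its isolated vertices removed, and identify the vertices of the other class with their positions. For $u\ne v$, let $a(u,v)$ be the number of pairs $i>j$ such that $i$ is a neighbour of $u$ and $j$ is a neighbour of $v$. The number of crossings of an order $\sigma$ is $\sum_{\sigma(u)<\sigma(v)}a(u,v)$.

The weights $a$ need not satisfy \eqref{tri}. Form the copied instance in which $\omega_u$ is the degree of $u$; it has one element for each edge. Let $X_u$ be a uniformly chosen neighbour of $u$, independently for each $u$. The weight from a copy of $u$ to a copy of $v\ne u$ is $\mathbb P(X_u>X_v)$, and for distinct $u,v,z$,
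\[
\mathbb P(X_u>X_v)\le\mathbb P(X_u>X_z)+\mathbb P(X_z>X_v).
\]
If two of the three elements in \eqref{tri} are copies of the same vertex, then either the left side is zero or it equals one of the terms on the right. So the copied instance satisfies \eqref{tri}. Apply Theorem \ref{T:main} to it, and then Lemma \ref{L:copy}. \qed

\section{Concluding remarks}

The scheme settles the approximability of the three problems, but it is not practical. Its doubly exponential dependence on $1/\alpha$ comes from Lemma \ref{L:mass}, since the number of errors may vary by a factor exponential in $T$ inside one block. We do not know whether a singly exponential dependence is possible.

A second question is whether it suffices that $d$ be a pseudometric, with no condition on $c$ itself. This would cover the present weights, tournaments and bipartite tournaments at once. The lemmas of Section \ref{S:errors} hold in that generality, but \eqref{compare} and Lemmas \ref{L:S1}--\ref{L:S3} use the full inequality \eqref{tri}.

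\end{document}
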